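\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}

\title{On inversions and the fibering of random 3--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Alexander polynomial of a 3--manifold whose Heegaard diagram is produced by a random walk on the mapping class group, using the inversion induced by a hyperelliptic involution. We show that a random 3--manifold with torus boundary, of any fixed genus, fibers over the circle with exponentially small probability. In genus 2 this proves a conjecture of Dunfield and D~Thurston on tunnel number one manifolds.
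\end{abstract}

\section{Introduction}

Let $\Sigma$ be the boundary of an orientable handlebody of genus $g\ge2$, and let $\beta$ be a collection of $g-1$ disjoint simple closed curves on $\Sigma$ with connected complement. For $f$ in the mapping class group $\Mod(\Sigma)$ let $M(f)$ be the result of attaching 2--handles to the handlebody along $f(\beta)$. Its boundary is a torus, and for $g=2$ we obtain the \emph{tunnel number one} manifolds with connected boundary. Given a probability measure $\mu$ on $\Mod(\Sigma)$, we write $w_N$ for the product of $N$ independent elements with law $\mu$, and we call $M(w_N)$ a \emph{random 3--manifold}.

These manifolds all have positive first Betti number, so homology does not prevent them from fibering over the circle. Dunfield and D~Thurston \cite{DT} proved that a tunnel number one manifold fibers with asymptotic probability $0$ when the attaching curve is chosen at random in coordinates on the space of measured laminations. For curves given by random words they had experimental evidence, and they conjectured a positive answer to the following:

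\begin{Question}\label{q1}
Let $g=2$ and let $\mu$ be uniform on a finite symmetric generating set of $\Mod(\Sigma)$. Does the probability that $M(w_N)$ fibers over the circle tend to $0$?
\end{Question}

Their proof depends on Brown's criterion \cite{Br} for groups with two generators and one relator, so it does not apply in higher genus.

\begin{Question}\label{q2}
Is the same true for $g\ge3$?
\end{Question}

To our knowledge both questions have remained open. Fix a hyperelliptic involution $\iota$ of $\Sigma$. Its centralizer in $\Mod(\Sigma)$ is the \emph{hyperelliptic group}; for $g=2$ this is all of $\Mod(\Sigma)$ (see Birman and Hilden \cite{BH}). We prove:

\begin{Theorem}\label{main}
Let $g\ge2$, and suppose that the semigroup generated by the support of $\mu$ contains the hyperelliptic group. Then there are constants $C$ and $\rho<1$ such that $M(w_N)$ fibers over the circle with probability at most $C\rho^N$.
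\end{Theorem}

The measure need not be symmetric or finitely supported, and no moment condition is imposed. In particular:

\begin{Corollary}
Questions \ref{q1} and \ref{q2} have positive answers.
\end{Corollary}

The obstruction we find is the leading coefficient of the Alexander polynomial, which is $\pm1$ for a fibered manifold with $b_1=1$. In the next statement $\beta$ may also consist of $g$ curves, in which case we cap off the boundary sphere and $M(f)$ is closed. A separating curve is called \emph{symmetric} if it is essential and invariant under $\iota$.

\begin{Theorem}\label{alex}
Let $g\ge2$ and $q\ge2$. Suppose that the semigroup generated by the support of $\mu$ contains the Dehn twists about all symmetric separating curves and their inverses. Then there are constants $C$ and $\rho<1$ such that the event
\[
b_1(M(w_N))=1\quad\text{and}\quad q\text{ does not divide the leading coefficient of }\Delta_{M(w_N)}
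\]
has probability at most $C\rho^N$.
\end{Theorem}

This applies to walks on the Torelli group as well. Thus random homology solid tori and random homology $S^1\times S^2$'s do not fiber either.

Boileau and Weidmann \cite{BW} study a hyperelliptic involution through its \emph{inversion}, the automorphism of the fundamental group that sends the generators to their inverses. For Seifert manifolds they use that an inversion singles out one lift of a generating pair of the base group among all its translates by the fiber. Something similar happens in the universal abelian cover of $\Sigma$. Once half-integral translates are allowed, the inversion singles out one lift of each symmetric separating curve. The equivariant intersection form of these lifts is symplectic and can be written down explicitly. From it we build a finite list of multitwists whose $q$--th powers, inserted into a gluing map, usually raise the degree of the Alexander polynomial. They do not change it modulo $q$, so the new leading coefficient is divisible by $q$.

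The plan of excluding fibrations by a fixed pattern that a long gluing must contain is that of the ``magic splitting sequence'' in \cite{DT}. The random walk model is due to Dunfield and W~Thurston \cite{DW}; see Kowalski \cite{Ko} for the homology and Maher \cite{Ma} for the geometry of the resulting closed manifolds. The action of separating twists on the homology of abelian covers is classical, see Suzuki \cite{Su}. Baik et al.\ \cite{Ba} used the action of the Torelli group on cyclic covers to prove exponential torsion growth for random 3--manifolds. Our finite list is modelled on the sets of proximal maps of Abels, Margulis and Soifer \cite{AMS}, and we isolate it inside the walk as Gou\"ezel \cite{Go} does with Schottky sets.

\section{Preliminaries}

Throughout we put $n=g-1$ and $\Lambda=\Z[t^{\pm1}]$. The \emph{degree} of a Laurent polynomial is its largest exponent. We extend it to the field $\F=\Q(t^{1/2})$ by $\deg(x/y)=\deg x-\deg y$ and $\deg0=-\infty$. A bar denotes the involution $t^{1/2}\mapsto t^{-1/2}$.

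Let $\varphi\in H^1(\Sigma;\Z)$ be primitive and let $\Sigma_\varphi$ be the associated infinite cyclic cover. Cutting $\Sigma$ along a simple closed curve dual to $\varphi$ shows that $H_1(\Sigma_\varphi)\cong\Lambda^{2n}\oplus\Lambda/(t-1)$, where the second summand is generated by a lift of that curve. Let $V_\varphi\cong\Lambda^{2n}$ be the quotient by this summand. It carries the pairing
\[
\langle x,y\rangle=\sum_{k\in\Z}(x\cdot t^ky)\,t^k,
\]
which is linear in $x$ and conjugate linear in $y$. A separating curve $c$ lifts to a closed curve $\tilde c$. The Dehn twist $T_c$ lifts to the product of the twists about all $t^k\tilde c$, and with the appropriate sign convention this lift acts on $V_\varphi$ by
\begin{equation}\label{twist}
x\longmapsto x+\langle x,\tilde c\rangle\,\tilde c .
\end{equation}
Products of separating twists will always act on $V_\varphi$ through these lifts.

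A \emph{system} is a collection of disjoint simple closed curves with connected complement. Let $\alpha$ be a system of $g$ curves and $\beta$ a system of $g-1$ or $g$ curves. We write $M(\alpha,\beta)$ for the manifold obtained from $\Sigma\times[0,1]$ by attaching 2--handles along $\alpha\times0$ and $\beta\times1$ and capping off boundary spheres. If $\alpha$ is a meridian system of the handlebody of the introduction, then $M(f)=M(\alpha,f\beta)$.

Suppose that $M=M(\alpha,\beta)$ has $b_1(M)=1$, and let $\varphi$ generate $H^1(M;\Z)$. It restricts to a primitive class on $\Sigma$, which we also call $\varphi$. The \emph{Alexander polynomial} $\Delta_M$ is the order of the $\Lambda$--module $H_1(M_\varphi)$, where $M_\varphi$ is the infinite cyclic cover. It is defined up to units and is symmetric up to units (see Milnor \cite{Mi}), so its leading coefficient is well defined up to sign. If $M$ fibers, then $\Delta_M$ is the characteristic polynomial of the monodromy on the homology of the fiber, and the leading coefficient is $\pm1$.

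\begin{Lemma}\label{det}
In this situation let $A,B\subset V_\varphi$ be the submodules generated by the lifts of $\alpha$ and of $\beta$. They are free of rank $n$, and
\[
\Delta_M=\ba\wedge\bb\in\textstyle\bigwedge^{2n}V_\varphi\cong\Lambda,
\]
where $\ba$ and $\bb$ generate $\bigwedge^nA$ and $\bigwedge^nB$.
\end{Lemma}

\begin{proof}
The module $H_1(M_\varphi)$ is the quotient of $H_1(\Sigma_\varphi)$ by the lifts of $\alpha$ and $\beta$. Handle slides do not change the submodules generated by these lifts. After such slides the last curve of $\alpha$ is dual to $\pm\varphi$, and so is the last curve of $\beta$ if there are $g$ of them. The lift of such a curve generates the summand $\Lambda/(t-1)$. Hence $H_1(M_\varphi)=V_\varphi/(A+B)$, and each of $A$ and $B$ has $n$ generators. This is a square presentation, so its determinant is $\Delta_M$. Finally $H_1(M_\varphi)/(t-1)$ is the kernel of $\varphi\colon H_1(M)\to\Z$, which is finite. Thus $\Delta_M(1)\ne0$ and the $2n$ generators are independent.
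\end{proof}

The following observation is the source of the divisibility in Theorem \ref{alex}.

\begin{Lemma}\label{modq}
Keep this notation, and let $T$ be the product of the twists about some disjoint separating curves. Then $M'=M(\alpha,T^q\beta)$ has $b_1(M')=1$. If $\deg(\ba\wedge T^q\bb)>\deg(\ba\wedge\bb)$, then $q$ divides the leading coefficient of $\Delta_{M'}$.
\end{Lemma}

\begin{proof}
As $T$ acts trivially on $H_1(\Sigma)$, neither $b_1$ nor $\varphi$ changes. By Lemma \ref{det} we have $\Delta_{M'}=\ba\wedge T^q\bb$. By \eqref{twist} the action of $T^q$ on $V_\varphi$ is trivial modulo $q$. So $\ba\wedge T^q\bb\equiv\ba\wedge\bb$ modulo $q$, and the claim follows.
\end{proof}

We also need two general facts, one from linear algebra and one from probability.

\begin{Lemma}\label{position}
Let $E$ be a symplectic space of dimension $2k$ over a field $K$ of characteristic $0$, let $X\subset E$ be Lagrangian, and let $\Gamma\le\Sp(E)$ be Zariski dense. For every $m$ there are $h_1,\dots,h_m\in\Gamma$ such that each $k$--dimensional subspace of $E\otimes\bar K$ meets at most $k^2$ of the spaces $h_iX\otimes\bar K$ non-trivially.
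\end{Lemma}

\begin{proof}
We work over the algebraic closure $\bar K$. Every $k$--dimensional subspace $W$ has a Lagrangian complement. Indeed, if $L$ is isotropic of dimension $j<k$ and $L\cap W=0$, then $\dim L^\perp=2k-j>\dim(L+W)$, so $L$ can be enlarged. Hence the $h\in\Sp(E)$ with $hX\cap W=0$ form a non-empty open set.

Let $Z(h)$ be the closed set of all $W$ with $hX\cap W\neq0$ in the Grassmannian, which has dimension $k^2$. We choose the $h_i$ one at a time so that any $s$ of the sets $Z(h_i)$ intersect in dimension at most $k^2-s$. To make the next choice, pick a point in each irreducible component of each intersection formed so far, including the whole Grassmannian. Since $\Sp(E)$ is irreducible and $\Gamma$ is dense, some $h\in\Gamma$ has $Z(h)$ missing all these points. In the end any $k^2+1$ of the sets $Z(h_i)$ have empty intersection.
\end{proof}

\begin{Lemma}\label{twosided}
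Let $i_1,\dots,i_k$ be independent and uniform in $\{1,\dots,m\}$. Let $S_j$ and $S_j'$ be subsets of size at most $m/16$, where $S_j$ is a function of $i_1,\dots,i_{j-1}$ and $S'_j$ is a function of $i_{j+1},\dots,i_k$. The probability that $i_j\in S_j\cup S'_j$ for all $j$ is at most $2\cdot2^{-k}$.
\end{Lemma}

\begin{proof}
On this event there is a set of at least $k/2$ indices $j$ which all satisfy $i_j\in S_j$, or which all satisfy $i_j\in S_j'$. Fix the set and the alternative. Revealing the variables in increasing order in the first case, and in decreasing order in the second, bounds the probability by $16^{-k/2}=4^{-k}$. There are at most $2\cdot2^k$ possibilities.
\end{proof}

\section{The inversion and symmetric curves}\label{sec:inv}

We view $\Sigma$ as the double cover of the Riemann sphere branched over real points $P_1<\dots<P_{2g+2}$, with covering involution $\iota$. A symmetric separating curve is the preimage of a simple closed curve that has an odd number of branch points, at least three, on each side. The involution preserves the orientation of such a curve.

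Write $H=H_1(\Sigma;\Z)$ multiplicatively. The involution induces the inversion $h\mapsto h^{-1}$ of $H$. So if $\hat\iota$ is a lift of $\iota$ to the universal abelian cover $\hat\Sigma$, then $\hat\iota h=h^{-1}\hat\iota$ for all $h\in H$. We fix $\hat\iota$. Let $R$ be the ring obtained from $\Z[H]$ by adjoining square roots of the elements of $H$, that is, the group ring of the lattice $\frac12H$. We denote the inversion on $R$ by a bar and put
\[
[\xi]=\xi^{1/2}-\xi^{-1/2}\qquad(\xi\in H).
\]

Let $c$ be an oriented symmetric separating curve and $\hat c\subset\hat\Sigma$ a lift. Then $\hat\iota\hat c=h_c\hat c$ for a unique $h_c\in H$. The formal translate $h_c^{1/2}\hat c$ is fixed by the inversion and does not depend on the choice of $\hat c$. The pairing of two such translates is
\[
(c,d)=h_c^{1/2}h_d^{-1/2}\sum_{h\in H}(\hat c\cdot h\hat d)\,h\ \in R .
\]

\begin{Lemma}\label{pairing}
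Let $c$ and $d$ be symmetric separating curves. Then the following hold:
\begin{enumerate}
\item $\overline{(c,d)}=(c,d)=-(d,c)$. If $c$ and $d$ are disjoint then $(c,d)=0$.
\item Suppose that the images of $c$ and $d$ in the sphere cross in exactly two points. Of the four complementary regions, two opposite ones contain an even number of branch points. If $\xi,\eta\in H$ are the classes of lifts of their boundaries, then
\[
(c,d)=\pm[\xi][\eta].
\]
This is non-zero if both of these regions contain branch points.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) As $\hat\iota$ preserves orientation, $\hat c\cdot h\hat d=h_c\hat c\cdot h^{-1}h_d\hat d$. So the sum $\sum(\hat c\cdot h\hat d)h$ equals $h_dh_c^{-1}$ times its conjugate, which gives $\overline{(c,d)}=(c,d)$. Skew symmetry of the intersection number gives $(d,c)=-\overline{(c,d)}$. The last claim is clear.

(2) Two adjacent regions form a disc bounded by the image of $c$ or of $d$, so the parities alternate. The boundary of an even region lifts to two closed curves, which are exchanged by $\iota$. Along $c$ the crossings with $d$ occur in the order $x_0,x_1,x_2=\iota x_0,x_3=\iota x_1$, and their signs alternate because $d$ separates. Each arc of $c$ between consecutive crossings forms, together with an arc of $d$, a lift of the boundary of an even region. Orient these loops along $c$, and let $\xi$ and $\eta$ be the classes of those through $x_0,x_1$ and through $x_1,x_2$. The loop through $x_2,x_3$ is the image of the first under $\iota$, so its class is $\xi^{-1}$.

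If the point of $\hat c$ over $x_0$ lies on $u\hat d$, then the points over $x_1,x_2,x_3$ therefore lie on $\xi u\hat d$, $\xi\eta u\hat d$ and $\eta u\hat d$. Hence $\sum(\hat c\cdot h\hat d)h=\pm u(1-\xi)(1-\eta)$, and $(c,d)$ is $\pm[\xi][\eta]$ times a monomial. Both $(c,d)$ and $[\xi][\eta]$ are fixed by the inversion, so the monomial can be taken to be $1$.

Finally suppose that an even region contains a branch point. Join it to a branch point outside the region by an arc that crosses the boundary once. The preimage of the arc is a closed curve meeting each lift of the boundary once, so these lifts are non-trivial in $H$.
\end{proof}

A class $\varphi\in H^1(\Sigma;\Z)$ defines a homomorphism $R\to\F$, $x\mapsto x^\varphi$, by $h^{1/2}\mapsto t^{\varphi(h)/2}$. It commutes with the bars, and we extend it to fractions whose denominator it does not kill. If $x\in R$ is non-zero, then $x^\varphi\neq0$ for all $\varphi$ outside finitely many hyperplanes. For primitive $\varphi$ the translate $h_c^{1/2}\hat c$ defines an element of $V_\varphi\otimes\F$, which we again denote by $c$. Then $\langle c,d\rangle=(c,d)^\varphi$, and $T_c$ acts by $x\mapsto x+\langle x,c\rangle c$.

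We now choose specific curves. When $j-i$ is even and $2\le j-i\le 2g-2$, let $c(i,j)$ be the preimage of a round circle centered on the real axis which encloses exactly $P_i,\dots,P_j$, oriented arbitrarily. Two such circles can be made disjoint if their sets of indices are disjoint or nested. Otherwise they cross in two points. Put
\[
z_j=c(j,j+2)\quad(1\le j\le2n),\qquad c_k=c(2k+1,2g+1)\quad(1\le k\le n).
\]
We take the $c_k$ to be pairwise disjoint.

Let $a$ be the closed curve over the segment $[P_{2g+1},P_{2g+2}]$. Let $H_0\le H$ consist of the classes with zero intersection number with $a$, and choose $b\in H$ with $a\cdot b=1$. Let $R_0\subset R$ be the group ring of $\frac12H_0$ and $K$ its field of fractions. Then $R=R_0[\sigma^{\pm1}]$ with $\sigma=b^{1/2}$. The point of the next lemma is that the $z_j$ do not involve $\sigma$, while the $c_k$ do.

\begin{Lemma}\label{model}
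Let $J$ be the matrix with entries $J_{ij}=(z_i,z_j)$ and put $\omega(x,y)=x^{\mathsf T}Jy$. Then the following hold:
\begin{enumerate}
\item $J$ is antisymmetric with entries in $R_0$, its entries $J_{j,j+1}$ are non-zero, and $\det J\ne0$.
\item The vector $y_k=J^{-1}\big((z_j,c_k)\big)_j$ has the form $\sigma p_k+\sigma^{-1}p_k'$ with $p_k,p_k'\in K^{2n}$.
\item If $\varphi$ is primitive and $(\det J)^\varphi\neq0$, then $z_1,\dots,z_{2n}$ is a basis of $V_\varphi\otimes\F$. In this basis $T_{z_j}$ and $T_{c_k}$ act by the specializations of
\[
\tau_j\colon x\mapsto x+\omega(x,e_j)e_j\qquad\text{and}\qquad x\mapsto x+\omega(x,y_k)y_k,
\]
where $e_1,\dots,e_{2n}$ are the standard basis vectors.
\item The vectors $p_1,\dots,p_n$ are a basis of a Lagrangian subspace $X$ of $(K^{2n},\omega)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The circles defining the $z_j$ miss the segment $[P_{2g+1},P_{2g+2}]$. So the classes $\xi,\eta$ in Lemma \ref{pairing} lie in $H_0$, and $J_{ij}\in R_0$. For $z_j$ and $z_{j+1}$ the even regions contain $2$ and $2g-2$ branch points, so $J_{j,j+1}\ne0$.

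For $1\le j\le2n$ let $d_j=c(j+2,2g+1)$ if $j$ is odd and $d_j=c(j+2,2g+2)$ if $j$ is even. Then $(z_i,d_j)=0$ for $i<j$. Also $(z_j,d_j)\ne0$, because one even region contains $P_j$ and the other contains $P_{j+3}$. Choose a primitive $\varphi$ that kills none of the $(z_j,d_j)$. The matrix $(\langle z_i,d_j\rangle)$ is then triangular and invertible. As $V_\varphi\otimes\F$ has dimension $2n$, the $z_j$ form a basis and the pairing is non-degenerate. Thus $(\det J)^\varphi\ne0$.

(2) The curve $c_k$ can be made disjoint from $z_j$ unless $j\in\{2k-1,2k\}$. For $j=2k-1$ the even regions contain the branch points with indices
\[
\{2k-1,2k\}\quad\text{and}\quad\{2k+2,\dots,2g+1\},
\]
and for $j=2k$ those with indices
\[
\{2k+1,2k+2\}\quad\text{and}\quad\{1,\dots,2k-1\}\cup\{2g+2\}.
\]
In both cases the boundary of the first region misses the segment $[P_{2g+1},P_{2g+2}]$, and the boundary of the second crosses it once. So $(z_j,c_k)=\pm[\xi][\eta]$ with $1\ne\xi\in H_0$ and $\eta\in b^{\pm1}H_0$. Consequently $(z_j,c_k)=\sigma u_{jk}+\sigma^{-1}u'_{jk}$ with $u_{jk},u'_{jk}\in R_0$, and $u_{jk}\ne0$ exactly when $j\in\{2k-1,2k\}$. This proves (2). It also shows that the $p_k$ are independent, since the vectors $Jp_k$ are non-zero and have disjoint supports.

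(3) The $z_j$ have invertible Gram matrix $J^\varphi$, so they form a basis. If $c_k=\sum x_lz_l$, then $(z_j,c_k)^\varphi=\sum_lJ^\varphi_{jl}\bar x_l$, which says that $\bar x=y_k^\varphi$. By Lemma \ref{pairing} the vector $y_k$ is fixed by the inversion, so $x=y_k^\varphi$. It follows that $\langle\,\cdot\,,c_k\rangle=\omega^\varphi(\,\cdot\,,y_k^\varphi)$, and in the same way $\langle\,\cdot\,,z_j\rangle=\omega^\varphi(\,\cdot\,,e_j)$. Now use \eqref{twist}.

(4) For every $\varphi$ as in (3) we have $\omega(y_k,y_l)^\varphi=\langle c_k,c_l\rangle=0$. Hence $\omega(y_k,y_l)=0$. The coefficient of $\sigma^2$ in this identity is $\omega(p_k,p_l)$.
\end{proof}

\begin{Lemma}\label{dense}
The group $\Gamma=\langle\tau_1,\dots,\tau_{2n}\rangle$ is Zariski dense in $\Sp(K^{2n},\omega)$.
\end{Lemma}

\begin{proof}
Identify the symplectic Lie algebra with the symmetric square of $K^{2n}$. Since $K$ has characteristic $0$, the Lie algebra $\mathfrak g$ of the closure of $\Gamma$ contains every $e_j^2$. Let $E_j$ be the span of $e_1,\dots,e_j$ and suppose that $\mathrm{Sym}^2E_j\subset\mathfrak g$, as is true for $j=1$. For $x\in E_j$ the bracket of $xe_j$ and $e_{j+1}^2$ is a non-zero multiple of
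\[
\omega(e_j,e_{j+1})\,xe_{j+1}+\omega(x,e_{j+1})\,e_je_{j+1}.
\]
Recall that $\omega(e_j,e_{j+1})\ne0$. Taking $x=e_j$ gives $e_je_{j+1}\in\mathfrak g$, and then $xe_{j+1}\in\mathfrak g$ for all $x\in E_j$. So $\mathrm{Sym}^2E_{j+1}\subset\mathfrak g$, and we conclude by induction.
\end{proof}

\section{Twists that raise the degree}

In this section we construct the finite list of multitwists. By a \emph{symmetric multitwist} we mean the product of the Dehn twists about some disjoint symmetric separating curves. Fix $q\ge1$ and put $m=16n^2$.

Let $\varphi$ be primitive. We say that a family $T_1,\dots,T_m$ of symmetric multitwists is \emph{adapted} to $\varphi$ if one can assign to each $n$--dimensional subspace $A\subset V_\varphi\otimes\F$ a set $S(A)\subset\{1,\dots,m\}$ of size at most $n^2$ in such a way that
\begin{equation}\label{raise}
\deg(\ba\wedge T_i^q\bb)>\deg(\ba\wedge\bb)\qquad\text{whenever }i\notin S(A)\cup S(B).
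\end{equation}
Here $\ba$ and $\bb$ are generators of $\bigwedge^nA$ and $\bigwedge^nB$. The inequality does not depend on their choice or on the identification of $\bigwedge^{2n}(V_\varphi\otimes\F)$ with $\F$. What matters later is that the exceptional set splits into a part depending only on $A$ and a part depending only on $B$.

\begin{Proposition}\label{cone}
There are a non-empty open cone $U\subset H^1(\Sigma;\R)$ and a family $T_1,\dots,T_m$ that is adapted to every primitive class in $U$.
\end{Proposition}

\begin{proof}
Apply Lemma \ref{position} to the Lagrangian $X$ of Lemma \ref{model} and the group $\Gamma$ of Lemma \ref{dense}. This gives $h_1,\dots,h_m\in\Gamma$. Write $h_i$ as a word in the $\tau_j$, let $f_i$ be the same word in the $T_{z_j}$, and put
\[
T_i=f_i\,T_{c_1}\cdots T_{c_n}f_i^{-1}.
\]
This is a symmetric multitwist because $f_i$ commutes with $\iota$.

\smallskip
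\textbf{Step 1: the leading term in $\sigma$.}
If $(\det J)^\varphi\neq0$, then by Lemma \ref{model} the map $T_i^q$ acts by the specialization of
\[
L_i\colon x\longmapsto x+q\sum_{k=1}^n\omega(x,h_iy_k)\,h_iy_k .
\]
The entries of $h_i$ lie in $K$. So $L_i$ is a combination of $\sigma^2$, $1$ and $\sigma^{-2}$ with matrices over $K$ as coefficients, and the coefficient of $\sigma^2$ is $x\mapsto q\sum_k\omega(x,h_ip_k)h_ip_k$. The $n$--th exterior power of this last map is
\[
x_1\wedge\dots\wedge x_n\longmapsto q^n\det\big(\omega(x_r,h_ip_k)\big)_{r,k}\;h_ip_1\wedge\dots\wedge h_ip_n .
\]
Identify $\bigwedge^{2n}K^{2n}$ with $K$ by the standard basis, and define linear forms on $\bigwedge^nK^{2n}$ by
\[
\ell_i(\ba)=\ba\wedge h_ip_1\wedge\dots\wedge h_ip_n .
\]
As $h_iX$ is Lagrangian, its basis $h_ip_k$ extends to a symplectic basis. In that basis one sees that the determinant above is a constant non-zero multiple of $\ell_i(x_1\wedge\dots\wedge x_n)$. Therefore
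\begin{equation}\label{expand}
\ba\wedge L_i\bb=\kappa_i\,\sigma^{2n}\,\ell_i(\ba)\,\ell_i(\bb)+\sum_{r=-n}^{n-1}\sigma^{2r}Q_{i,r}(\ba,\bb),
\end{equation}
where $\kappa_i\in K$ is non-zero and the $Q_{i,r}$ are bilinear forms over $K$.

\smallskip
\textbf{Step 2: the cone.}
Let $I\subset\{1,\dots,m\}$ have $n^2+1$ elements. By the choice of the $h_i$, the forms $\ell_i$ with $i\in I$ have no common zero on the Grassmannian over $\bar K$. By the Nullstellensatz there is $D\ge1$ such that every Pl\"ucker coordinate $Y$ satisfies an identity
\begin{equation}\label{null}
Y^D=\sum_{i\in I}F_{I,Y,i}\,\ell_i+(\text{a combination of the Pl\"ucker relations})
\end{equation}
over $K$, with each $F_{I,Y,i}$ homogeneous of degree $D-1$. Fix such identities for all $I$ and $Y$.

Let $\mathcal F\subset K$ be the finite set consisting of $\det J$, the $\kappa_i$, the non-zero coordinates of the $p_k$ and $p_k'$, and the non-zero coefficients of all forms in \eqref{expand} and \eqref{null}. Write each element of $\mathcal F$ as a quotient of elements of $R_0$. Call $\varphi\in H^1(\Sigma;\R)$ \emph{generic} if it takes distinct values on the monomials of each of these numerators and denominators. This excludes finitely many hyperplanes. Let $|\varphi|_0$ be the maximum of $|\varphi|$ on a fixed basis of $H_0$. There is a constant $C_0>0$ such that, for all generic integral $\varphi$ and all $x\in\mathcal F$, the element $x^\varphi$ is defined and non-zero, and
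\[
|\deg x^\varphi|\le C_0|\varphi|_0 .
\]
We put
\[
U=\{\varphi\ \text{generic}:\ \varphi(b)>4C_0|\varphi|_0\}.
\]
This is an open cone. It is non-empty because $\varphi(b)$ can be chosen independently of the restriction of $\varphi$ to $H_0$.

\smallskip
\textbf{Step 3: the estimate.}
Let $\varphi\in U$ be primitive and put $s=\varphi(b)$ and $\delta=C_0|\varphi|_0$, so that $s>4\delta$. We specialize all the identities above and use the basis $z_j$ of $V_\varphi\otimes\F$. For a non-zero decomposable $\ba$ let $\|\ba\|$ be the largest degree of its Pl\"ucker coordinates. Evaluating \eqref{null} at $\ba$, for a coordinate of largest degree, gives
\[
D\|\ba\|\le\delta+(D-1)\|\ba\|+\max_{i\in I}\deg\ell_i(\ba).
\]
So each $I$ contains an index $i$ with $\deg\ell_i(\ba)\ge\|\ba\|-\delta$. Hence the set
\[
S(A)=\{i:\ \deg\ell_i(\ba)<\|\ba\|-\delta\}
\]
has at most $n^2$ elements. It depends only on the subspace $A$ represented by $\ba$.

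Let $i\notin S(A)\cup S(B)$. The first term on the right of \eqref{expand} has degree at least
\[
ns-3\delta+\|\ba\|+\|\bb\|,
\]
and every other term has degree at most $(n-1)s+\delta+\|\ba\|+\|\bb\|$. Since $s>4\delta$, the first term determines the degree of the sum. Thus
\[
\deg(\ba\wedge T_i^q\bb)\ge ns-3\delta+\|\ba\|+\|\bb\|>\|\ba\|+\|\bb\|\ge\deg(\ba\wedge\bb),
\]
which is \eqref{raise}.
\end{proof}

To pass from one cone to all classes we use a theorem of A'Campo \cite{AC}: the image of the hyperelliptic group in $\Sp(2g,\Z)$ contains the level $2$ congruence subgroup.

\begin{Corollary}\label{list}
There are finitely many families $(T_{\nu,1},\dots,T_{\nu,m})$, $1\le\nu\le r$, of symmetric multitwists such that for every primitive $\varphi$ at least one of them is adapted to $\varphi$.
\end{Corollary}

\begin{proof}
Let $f$ lie in the hyperelliptic group. By naturality the symmetric multitwists $fT_if^{-1}$ are adapted to all primitive classes in the open cone $U_f=\{\varphi:f^*\varphi\in U\}$.

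Given $0\ne\varphi\in H^1(\Sigma;\R)$, choose an integral $\psi\in U$ whose cup product $\varphi\cdot\psi$ with $\varphi$ is non-zero. For $k\in\Z$ the transvection $x\mapsto x+2k(x\cdot\psi)\psi$ lies in the level $2$ subgroup. It maps $\varphi$ into $U$ when $k(\varphi\cdot\psi)$ is large and positive. So the cones $U_f$ cover the unit sphere of $H^1(\Sigma;\R)$, and finitely many of them suffice.
\end{proof}

\section{Random 3--manifolds}

It remains to find the multitwists inside the random walk. Let $\mathcal S$ be the semigroup generated by the support of $\mu$. Under the hypothesis of either theorem it contains the identity. Let $d$ be the greatest common divisor of those $\ell\ge1$ with $\mu^{*\ell}(1)>0$.

\begin{Lemma}\label{marked}
Let $(x_\lambda)$ be a finite family in $\mathcal S$. There are $\ell\ge1$ and $0<\theta<1$ with the following property. The walk $w_N$ can be sampled as a product of $\lfloor N/\ell\rfloor$ independent factors followed by an independent remainder, where each factor is \emph{marked} with probability $\theta$, and a marked factor is $x_\lambda^d$ for a uniformly chosen label $\lambda$.
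\end{Lemma}

\begin{proof}
Every large multiple $\ell$ of $d$ satisfies $\mu^{*\ell}(1)>0$. If $\mu^{*k}(x)>0$ then $\mu^{*kd}(x^d)>0$. So for a large multiple $\ell$ of $d$ we have $\mu^{*\ell}(x_\lambda^d)>0$ for all $\lambda$. Let $\mu_1$ be the law of $x^d_\lambda$ for uniform $\lambda$. Then $\mu^{*\ell}=\theta\mu_1+(1-\theta)\mu_2$ for some small $\theta>0$ and some probability measure $\mu_2$. Group the steps of the walk into blocks of length $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alex}]
Take the families of Corollary \ref{list} for the exponent $qd$, and apply Lemma \ref{marked} to the elements $T_{\nu,i}^q\in\mathcal S$. A marked factor is then $T_{\nu,i}^{qd}$, with $\nu$ and $i$ independent and uniform. We reveal the walk in three stages.

First we reveal which factors are marked, together with all unmarked factors and the remainder. Marked factors act trivially on $H_1(\Sigma)$, so $b_1(M(w_N))$ is now determined. We may assume that it is $1$, and we choose a generator $\varphi$ of $H^1(M(w_N);\Z)\subset H^1(\Sigma;\Z)$. For a marked position $j$ write $w_N=f_j\,T_{\nu_j,i_j}^{qd}\,f_j'$, where $f_j$ and $f'_j$ are the products of the earlier and of the later factors. Then
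\[
M(w_N)\cong M\big(f_j^{-1}\alpha,\;T_{\nu_j,i_j}^{qd}f_j'\beta\big),
\]
and in this diagram the generator of the cohomology is $\varphi_j=f_j^*\varphi$. The class $\varphi_j$ is also determined at this stage.

Next we reveal the labels $\nu_j$. Call $j$ \emph{active} if the family with label $\nu_j$ is adapted to $\varphi_j$. By Corollary \ref{list} the marked positions are active independently, each with probability at least $1/r$. Let $k$ be the number of active positions. We also reveal $i_j$ at the inactive positions.

The $k$ remaining labels $i_j$ are independent and uniform. For active $j$ let $A_j$ and $B_j$ be the subspaces of $V_{\varphi_j}\otimes\F$ spanned by the lifts of $f_j^{-1}\alpha$ and of $f_j'\beta$. They have dimension $n$ by Lemma \ref{det}. The space $A_j$ depends only on the labels before $j$, and $B_j$ only on the labels after $j$. If $i_j\notin S(A_j)\cup S(B_j)$ for a single active $j$, then \eqref{raise} and Lemma \ref{modq} show that $qd$ divides the leading coefficient of $\Delta_{M(w_N)}$. By Lemma \ref{twosided} the conditional probability that there is no such $j$ is at most $2\cdot2^{-k}$.

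Given the first stage, the expectation of $2^{-k}$ is at most $(1-\frac1{2r})^{k'}$, where $k'$ is the number of marked factors. As $k'$ is binomially distributed, the event in the theorem has probability at most
\[
2\Big(1-\frac{\theta}{2r}\Big)^{\lfloor N/\ell\rfloor}.\qedhere
\]
\end{proof}

For Theorem \ref{main} we must also exclude $b_1\ge2$. Statements of this kind are known for finitely supported symmetric measures (compare \cite{DW,Ko}). The argument above gives one in the generality we need.

\begin{Lemma}\label{betti}
Under the hypotheses of Theorem \ref{main}, the probability that $b_1(M(w_N))\ne1$ decays exponentially in $N$.
\end{Lemma}

\begin{proof}
Let $a_1,\dots,a_g$ be the disjoint curves over the segments $[P_{2j-1},P_{2j}]$, $1\le j\le g$. They span a Lagrangian $X$ in $H_1(\Sigma;\Q)$, and the product $T$ of the twists about them lies in the hyperelliptic group. By A'Campo's theorem this group has Zariski dense image in $\Sp(2g,\Q)$. So Lemma \ref{position} provides $m'=16g^2$ elements $h_i$ of the hyperelliptic group in general position with respect to $X$. Define linear forms on $\bigwedge^gH_1(\Sigma;\R)$ by $\ell_i(\ba)=\ba\wedge h_ia_1\wedge\dots\wedge h_ia_g$.

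The decomposable unit vectors $\ba$ form a compact set, on which no $g^2+1$ of the $\ell_i$ have a common zero. Hence there is $\delta>0$ such that $S(\ba)=\{i:|\ell_i(\ba)|<\delta\}$ always has at most $g^2$ elements. The computation that gave \eqref{expand} shows that
\[
\ba\wedge h_iT^sh_i^{-1}\bb=\kappa_i\,s^g\,\ell_i(\ba)\,\ell_i(\bb)+O(s^{g-1})\qquad(s\to\infty)
\]
with $\kappa_i\ne0$, uniformly for decomposable unit vectors $\ba,\bb$. Fix a multiple $s$ of $d$ so large that the left side is non-zero whenever $i\notin S(\ba)\cup S(\bb)$.

Apply Lemma \ref{marked} to the elements $h_iT^{s/d}h_i^{-1}$, and extend $\beta$ to a system $\beta'$ of $g$ curves. For a marked position $j$ define $f_j$ and $f_j'$ as before. Let $\ba_j$ and $\bb_j$ be unit vectors representing the spans of $f_j^{-1}\alpha$ and $f_j'\beta'$ in $H_1(\Sigma;\R)$. If $i_j\notin S(\ba_j)\cup S(\bb_j)$ for some $j$, then the $2g$ curves of $\alpha$ and $w_N\beta'$ are independent in homology. In that case $b_1(M(w_N))=2g-(2g-1)=1$. By Lemma \ref{twosided} there is such a $j$ except with probability at most $2(1-\theta/2)^{\lfloor N/\ell\rfloor}$.
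\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $M(w_N)$ fibers, then either $b_1(M(w_N))\neq1$, or $b_1(M(w_N))=1$ and the leading coefficient of the Alexander polynomial is odd. The first event has exponentially small probability by Lemma \ref{betti}. The hyperelliptic group contains the twists about all symmetric separating curves, so the second has exponentially small probability by Theorem \ref{alex} with $q=2$.
\end{proof}

\begin{Remark}
The proof treats one cohomology class at a time. When the boundary consists of several tori, as happens for $g=2$ and a separating attaching curve, there are infinitely many primitive classes to exclude at once. We make no claim about that case.
\end{Remark}

\end{document}
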